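\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Atheorem}{Theorem}
\renewcommand{\theAtheorem}{\Alph{Atheorem}}
\newtheorem{Aproposition}[Atheorem]{Proposition}
\newtheorem{Acorollary}[Atheorem]{Corollary}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Cp}{C_{p^\infty}}
\newcommand{\Sub}{\mathcal{S}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[Characters and random subgroups of a minimax group]{Characters and random subgroups of a solvable minimax group}
\author{Claude}
\date{Autonomous unpublished manuscript}

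\begin{abstract}
We prove that every character of a virtually solvable minimax group is induced from a virtually abelian subquotient, answering a question of Levit and Vigdorovich. We also classify the ergodic invariant random subgroups of these groups, and determine which finitely generated virtually solvable groups of finite rank are permutation stable.
\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a countable group. A \emph{trace} on $G$ is a positive definite class function $\varphi$ with $\varphi(1)=1$, and a \emph{character} is an extreme point of the convex set of traces. Let $\Sub(G)$ be the set of subgroups of $G$, with the compact topology inherited from $2^G$. An \emph{invariant random subgroup} (IRS) is a conjugation-invariant Borel probability measure on $\Sub(G)$. The first notion goes back to Thoma \cite{Tho64}, and the second was named in \cite{AGV14}. For amenable groups, they govern stability in unitary groups \cite{HS18} and in symmetric groups \cite{BLT19} respectively.

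Characters of solvable groups have been described in a few classes. Howe \cite{How77} treated finitely generated nilpotent groups; see \cite{CM84} for other nilpotent groups. Levit and Vigdorovich \cite{LV22} treated metabelian groups and virtually polycyclic groups. In their results every character is induced from a virtually abelian subquotient, a property they call being \emph{almost monomial}. They asked whether all solvable minimax groups are almost monomial \cite[Question 6]{LV22}. They announced an intention to return to this, but we know of no earlier answer.

In this article, a \emph{minimax group} is a virtually solvable group having a finite subnormal series in which each factor is finite, infinite cyclic, or a quasi-cyclic group $\Cp=\Z[1/p]/\Z$. Every finitely generated virtually solvable group of finite Pr\"ufer rank is minimax \cite[Theorem 10.38]{Rob72}. The number of infinite factors in the series is the \emph{height} $h(G)$. An abelian minimax group is \emph{Artinian} if it is torsion; it is then a direct sum of finitely many finite and quasi-cyclic groups.

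A polycyclic group has countably many subgroups, so any measure on them is atomic. This fails for minimax groups, even abelian ones. Cornulier, Guyot and Pitsch \cite{CGP10} determined the topology of $\Sub(A)$ for abelian minimax $A$, and Cantor sets occur in it as soon as $A$ maps onto some $\Cp^2$. Their method is to weigh subgroups by an integer, built from the height, that is constant on commensurability classes, and to reduce to Artinian quotients. We use the same two devices, with sets of positive measure playing the part of neighbourhoods.

Given a probability measure $\nu$ on $\Sub(G)$, say that $E\le G$ is \emph{charged} if $\nu\{S\mid E\le S\}>0$.

\begin{Aproposition}[Proposition \ref{p:main}]\label{A}
Let a countable group $\Gamma$ act by automorphisms on an abelian minimax group $A$, preserving a probability measure on $\Sub(A)$. Then every charged subgroup of maximal height is commensurable to a charged subgroup with finite $\Gamma$-orbit.
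\end{Aproposition}

Traces lead to such measures: the restriction of a trace to an abelian normal subgroup $A$ is the average of a random element of the dual group, whose kernel is a random point of $\Sub(A)$.

To state the main result, let $G_1\le G$ have finite index and let $N\le M$ be normal subgroups of $G_1$. Let $\psi$ be a $G_1$-invariant trace on $M/N$, and let $\tilde\psi$ be its lift to $M$, extended by zero to $G$. As in \cite{LV22}, the trace \emph{induced} from $\psi$ is
$$g\longmapsto\frac1{[G:G_1]}\sum_{t\in G/G_1}\tilde\psi(t^{-1}gt).$$

\begin{Atheorem}[Theorem \ref{t:char}]\label{B}
Every character of a minimax group is induced from a subquotient $M/N$ whose centre has finite index. In particular, solvable minimax groups are almost monomial.
\end{Atheorem}

Finite generation is not assumed. The minimax hypothesis cannot be weakened to finite Pr\"ufer rank (Paragraph \ref{s:ex1}).

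We turn to random subgroups. Keep $G_1,N,M$ as above, and suppose that $M/N$ is abelian and Artinian. Then $\Aut(M/N)$ is a profinite group; let $\K$ be the closure in it of the image of $G_1$. Each $\K$-orbit in $\Sub(M/N)$ carries a unique $\K$-invariant probability measure. View it as a measure on the subgroups of $G$ lying between $N$ and $M$, and average its conjugates over $G/G_1$. We call the resulting IRS \emph{homogeneous}.

\begin{Atheorem}[Theorem \ref{t:irs}]\label{C}
The ergodic IRS of a minimax group are exactly the homogeneous ones. Such an IRS has finite support unless $M/N$ contains $\Cp^2$ for some prime $p$.
\end{Atheorem}

Infinite support does occur. If $\Z$ acts on $\Cp^2$ by $(x,y)\mapsto(x+y,y)$, the graphs $\{(\lambda y,y)\}$ with $\lambda\in\Z_p$ form one $\K$-orbit. Outside the minimax class nothing of this kind holds: the lamplighter group has a very large supply of ergodic IRS \cite{BGK15}.

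\begin{Acorollary}[Corollary \ref{c:free}]\label{D}
Let a minimax group act faithfully on a standard probability space, preserving the measure. If every finite index subgroup is ergodic, then the action is essentially free.
\end{Acorollary}

Finally, let $d$ be the normalized Hamming distance on $\Sym(n)$. A finitely generated group $G$ is \emph{permutation stable} if, whenever maps $f_n\colon G\to\Sym(n)$ satisfy $d(f_n(gh),f_n(g)f_n(h))\to0$ for all $g,h$, there are homomorphisms $\rho_n\colon G\to\Sym(n)$ with $d(f_n(g),\rho_n(g))\to0$ for all $g$. Becker, Lubotzky and Thom \cite{BLT19} showed that virtually polycyclic groups and the groups $\mathrm{BS}(1,n)$ are stable, and that Abels' group is not. All of these are minimax. Their sufficient condition requires $\Sub(G)$ to be countable, which already excludes $\Z[1/2]^2\rtimes\Z$. We obtain a complete answer in finite rank.

\begin{Atheorem}[Theorem \ref{t:stab}]\label{E}
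For a finitely generated virtually solvable group $G$ of finite Pr\"ufer rank, the following are equivalent:
\begin{itemize}
\item[$(i)$] $G$ is permutation stable;
\item[$(ii)$] every quotient of $G$ is residually finite;
\item[$(iii)$] $G$ satisfies max-n, the ascending chain condition on normal subgroups.
\end{itemize}
\end{Atheorem}

Finitely generated metabelian groups satisfy max-n \cite{Hal54}, which gives the following.

\begin{Acorollary}\label{F}
Finitely generated metabelian groups of finite Pr\"ufer rank are permutation stable.
\end{Acorollary}

This settles the finite rank case of the question of Levit and Lubotzky \cite{LL22} on the stability of metabelian groups. Our method says nothing about infinite rank, where stability has been proved for lamplighter groups \cite{LL22} and free metabelian groups \cite{Ish26}.

\setcounter{tocdepth}{1}
\tableofcontents

Section \ref{s:pre} collects what we need on minimax groups and traces. Section \ref{s:ab} concerns abelian groups only and proves Proposition \ref{A}. In Section \ref{s:tr} we deduce a vanishing result for traces, and then Theorem \ref{B}. Section \ref{s:irs} applies the same vanishing result to random subgroups and proves Theorems \ref{C} and \ref{E}.

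\section{Preliminaries}\label{s:pre}

We write $g^x=x^{-1}gx$ and $[g,x]=g^{-1}g^x$. A subgroup is \emph{almost normal} if it has finitely many conjugates.

\subsection{Minimax groups}

Subgroups and quotients of minimax groups are minimax. By the Schreier refinement theorem, the height does not depend on the series. It is monotone under inclusion and additive in extensions, and it vanishes exactly on finite groups. Hence it is unchanged on passing to a subgroup of finite index. For abelian groups it is the height of \cite{CGP10}.

We use the following structure theorem \cite[Theorem 10.33]{Rob72}; see also \cite[Chapter 5]{LR04}.

\begin{theorem}[Robinson]\label{t:rob}
Let $G$ be a minimax group and $D$ the intersection of its finite index subgroups. Then $D$ is a direct sum of finitely many quasi-cyclic groups, and $G/D$ is virtually torsion-free. If $G$ is solvable and $D=1$, the Fitting subgroup of $G$ is nilpotent.
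\end{theorem}

Call a subgroup of $G$ \emph{dense} if it lies in no proper subgroup of finite index. The next lemma is standard; compare \cite{KKN17}.

\begin{lemma}\label{l:dense}
A minimax group $G$ has a finitely generated dense subgroup. It has finitely many subgroups of each finite index.
\end{lemma}
\begin{proof}
Let $L$ be generated by lifts of generators of the finite and cyclic factors of a series. Quasi-cyclic factors become trivial in a finite quotient of $G$. So $L$ maps onto every finite quotient, and is dense.

Two homomorphisms $G\to\Sym(n)$ agree on a subgroup of finite index, so they are equal if they agree on $L$. Thus there are finitely many such homomorphisms, and finitely many subgroups of index $n$.
\end{proof}

\subsection{Traces and masses}

Let $\varphi$ be a trace on a countable group $G$. Write $\varphi(g)=\langle\pi(g)\xi,\xi\rangle$, with $\pi$ a unitary representation and $\xi$ a unit vector. The set $\{\varphi=1\}$ is a normal subgroup, called the kernel, and $\varphi$ factors through the quotient by it.

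For $E\le G$, let $p_E$ be the orthogonal projection onto the $E$-fixed vectors. The \emph{mass} of $E$ is
$$m_\varphi(E)=\|p_E\xi\|^2.$$
It is non-increasing in $E$. The vector $p_E\xi$ is the point of least norm in the closed convex hull of $\pi(E)\xi$. So the mass depends only on $\varphi|_E$, and not on $(\pi,\xi)$. For the same reason it is unchanged on dividing by the kernel.

The following two ways of exploiting $\varphi(g)\ne0$ are classical; see \cite{How77,Bek07,LV22}.

\begin{lemma}\label{l:tools}
Suppose that $\varphi(g)\neq0$.
\begin{itemize}
\item[(a)] If $E\le G$ and all elements of $gE$ are conjugate to $g$, then $m_\varphi(E)>0$.
\item[(b)] For every $x\in G$ there is $n\ge1$ with $\varphi([g,x^n])\ne0$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) The equality $\langle\pi(g)v,\xi\rangle=\varphi(g)$ holds for $v\in\pi(E)\xi$, hence for $v=p_E\xi$. So $p_E\xi\ne0$.

(b) The unit vectors $v_n=\pi(g^{x^n})\xi$ satisfy $\langle v_n,v_m\rangle=\varphi([g,x^{n-m}])$ and $\langle v_n,\xi\rangle=\varphi(g)$. By Bessel's inequality they are not pairwise orthogonal.
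\end{proof}

\section{The height and invariant measures on $\Sub(A)$}\label{s:ab}

In this section $A$ is an abelian minimax group, written additively. A countable group $\Gamma$ acts on $A$ by automorphisms, and $\nu$ is a $\Gamma$-invariant probability measure on $\Sub(A)$. For $E\le A$ we put
$$U(E)=\{S\in\Sub(A)\mid E\le S\}.$$
This set is closed, and $U(E)\cap U(E')=U(E+E')$.

\subsection{Charged subgroups and commensurability}

The zero subgroup is charged, and heights are bounded by $h(A)$. So charged subgroups of maximal height exist. The next argument is modelled on Furstenberg's treatment of measures on projective space \cite{Fur76}, with the height in place of the dimension.

\begin{lemma}\label{l:class}
If $E$ is a charged subgroup of maximal height, then its commensurability class has a finite $\Gamma$-orbit.
\end{lemma}
\begin{proof}
Let $E',E''$ be translates of $E$ that are not commensurable. One of them has infinite index in $E'+E''$, so $h(E'+E'')>h(E)$. By maximality, $U(E')\cap U(E'')$ is a null set. Since $U(E')$ and $U(E'')$ both have measure $\nu(U(E))>0$, the orbit contains at most $1/\nu(U(E))$ classes.
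\end{proof}

\subsection{From commensurated to invariant subgroups}

An invariant commensurability class need not contain an invariant subgroup: consider the class of $\Z$ in $\Z[1/p]$ under multiplication by $p$. The theorem of Bergman and Lenstra \cite{BL89} produces an invariant subgroup when the indices are uniformly bounded. We have no such bound, and use instead a bound on the number of translates needed.

\begin{lemma}\label{l:few}
Let $T$ be an Artinian abelian group. There is an integer $k$ such that the sum of any finite family of finite subgroups of $T$ is the sum of at most $k$ members of the family.
\end{lemma}
\begin{proof}
Let $k_p$ be the $\F_p$-dimension of $T[p]=\{t\mid pt=0\}$. The sum $k=\sum_pk_p$ is finite. Let $F$ be the sum of the family. As $F$ is finite, $\dim F/pF=\dim F[p]\le k_p$. For each $p$, select at most $k_p$ members whose images span $F/pF$. Let $F'$ be the sum of all the selected members. Then $F'+pF=F$ for all $p$, so the finite group $F/F'$ is divisible, hence zero.
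\end{proof}

\begin{proposition}\label{p:main}
Every charged subgroup $E$ of maximal height is commensurable to a charged subgroup with finite $\Gamma$-orbit. In particular, if some infinite subgroup is charged, then so is some infinite subgroup with finite orbit.
\end{proposition}
\begin{proof}
Let $\Gamma_0$ be the stabilizer of the commensurability class of $E$. It has finite index by Lemma \ref{l:class}. The subgroup $B=\sum_{\gamma\in\Gamma_0}\gamma E$ is $\Gamma_0$-invariant. The quotient $B/E$ is torsion, hence Artinian; let $k$ be given by Lemma \ref{l:few} for $B/E$.

Let $U$ be the set of $S\in\Sub(A)$ containing a finite index subgroup of $E$. It is $\Gamma_0$-invariant, and $\nu(U)>0$. For every $m\ge1$ the group $E/mE$ is minimax of finite exponent, hence finite. So $U$ is the increasing union of the sets $U(n!E)$. Fix $m\geq1$ with
$$\nu\bigl(U\setminus U(mE)\bigr)\le\frac{\nu(U)}{2(k+1)}.$$
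By invariance, the same bound holds for $\gamma(mE)$, for all $\gamma\in\Gamma_0$.

For a finite set $\Phi\subset\Gamma_0$, put $B_\Phi=E+\sum_{\gamma\in\Phi}\gamma E$. By the choice of $k$, the group $B_\Phi$ is a sum of at most $k+1$ translates of $E$ under $\Gamma_0$. So $mB_\Phi$ is a sum of at most $k+1$ such translates of $mE$, and therefore
$$\nu(U(mB_\Phi))\ge\nu(U)/2.$$
Letting $\Phi$ increase to $\Gamma_0$, we get $\nu(U(mB))\ge\nu(U)/2$.

Thus $mB$ is charged and $\Gamma_0$-invariant. It contains $mE$, and by maximality it has the same height. So it is commensurable to $E$.
\end{proof}

\section{The support of a trace}\label{s:tr}

From now on $G$ is a minimax group, except in Paragraph \ref{s:ex1}.

\subsection{Reduced traces}

\begin{definition}
A trace $\varphi$ on $G$ is \emph{reduced} if $m_\varphi(N)=0$ for every infinite almost normal subgroup $N$.
\end{definition}

\begin{lemma}\label{l:red}
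Let $\varphi$ be a reduced trace with $\varphi(g)\ne0$. Let $E$ be a subgroup of an abelian normal subgroup $A$ of $G$. If all elements of $gE$ are conjugate to $g$, then $E$ is finite.
\end{lemma}
\begin{proof}
By Bochner's theorem, $\varphi(a)=\int\chi(a)\,d\beta(\chi)$ for $a\in A$, where $\beta$ is a $G$-invariant probability measure on the dual of $A$. Let $\nu$ be the image of $\beta$ under the equivariant Borel map $\chi\mapsto\ker\chi$. Computing masses in $L^2(\beta)$ gives
$$m_\varphi(E')=\nu(U(E'))\qquad\text{for all }E'\le A.$$
By Lemma \ref{l:tools}(a), $E$ is charged. If $E$ were infinite, Proposition \ref{p:main} would give an infinite almost normal subgroup of positive mass.
\end{proof}

\subsection{The subgroup $Y$}

Let $D$ be as in Theorem \ref{t:rob}, and let $C$ be its centralizer in $G$. Choose a solvable normal subgroup $G_0$ of finite index such that $G_0/D$ is torsion-free, and put $C_0=C\cap G_0$. Let $P/D$ be the Fitting subgroup of $C_0/D$.

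Then $P$ is normal in $G$, and $D$ is central in $P$. The group $C_0/D$ is residually finite, so by Theorem \ref{t:rob} the group $P/D$ is torsion-free nilpotent. In particular roots are unique in $P/D$: if $x^n=y^n$ with $n\ge1$, then $x=y$. Define
$$Y=\{g\in C\mid g\text{ centralizes a finite index subgroup of }P\}.$$
This is a normal subgroup of $G$ containing $D$. It plays the role that the FC-centre of the largest virtually nilpotent normal subgroup plays in \cite{LV22}.

\begin{lemma}\label{l:Y}
The centre $Z(Y)$ has finite index in $Y$.
\end{lemma}
\begin{proof}
By uniqueness of roots, $Y$ centralizes $P/D$. The Fitting subgroup of a solvable group contains its own centralizer, so $Y\cap C_0\le P$. Hence $Y\cap P$ has finite index in $Y$. It follows that the centralizer in $Y$ of each element of $Y$ has finite index.

Let $L$ be a finitely generated dense subgroup of $Y$. Its centralizer $C_Y(L)$ has finite index. If $g\in C_Y(L)$, then $C_Y(g)$ has finite index and contains $L$, so it equals $Y$. Thus $C_Y(L)=Z(Y)$.
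\end{proof}

\subsection{Vanishing}

\begin{proposition}\label{p:van}
Every reduced trace on $G$ vanishes outside $Y$.
\end{proposition}
\begin{proof}
Let $\varphi$ be reduced, and put $X=\{g\mid\varphi(g)\neq0\}$.

\emph{Step 1: $X\subset C$.} Let $g\in X$. The map $x\mapsto[g,x]$ is an endomorphism of $D$. Its image $E$ is divisible, and $gE$ consists of conjugates of $g$. By Lemma \ref{l:red}, $E$ is finite, hence trivial.

\emph{Step 2: let $R\le P$ satisfy $X\cap R\subset Y$. Then every $g\in X$ with $[g,P]\subset R$ belongs to $Y$.}

Fix $x\in P$. By Lemma \ref{l:tools}(b), there is a positive power $y$ of $x$ such that $a=[g,y]$ lies in $X$. As $a\in R$, we have $a\in Y$. So some $w=y^m$ with $m\ge1$ commutes with $a$. The element
$$b=[g,w]=a\,a^y\cdots a^{y^{m-1}}$$
lies in $Y\cap P$ and commutes with $w$. Consequently
$$g^{w^j}=gb^j\qquad\text{for all }j\in\Z.$$
Lemma \ref{l:red}, applied with $A=Z(Y)$, shows that $\langle b\rangle\cap Z(Y)$ is finite. By Lemma \ref{l:Y}, $b$ has finite order. Since $P/D$ is torsion-free, $b\in D$. So $g$ commutes with $w$ modulo $D$. As $w$ is a positive power of $x$, uniqueness of roots gives $[g,x]\in D$.

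This holds for all $x\in P$. Since $D$ is central in $P$, the map $x\mapsto[g,x]$ is a homomorphism $P\to D$. Its image is finite, again by Lemma \ref{l:red}. So its kernel, the centralizer of $g$ in $P$, has finite index. Together with Step 1, this gives $g\in Y$.

\emph{Step 3.} Let $D=Z_0\le Z_1\le\dots\le Z_c=P$ be the preimage of the upper central series of $P/D$. We have $Z_0\subset Y$ and $[Z_{i+1},P]\subset Z_i$. By Step 2 and induction, $X\cap Z_i\subset Y$ for all $i$. So Step 2 applies with $R=P$. Every $g\in G$ satisfies $[g,P]\subset P$, hence $X\subset Y$.
\end{proof}

\subsection{Conclusion for characters}

It remains to pass from a character to a reduced trace. The Clifford-type decomposition used for this is standard; compare \cite{LV22}.

\begin{theorem}\label{t:char}
Let $\varphi$ be a character of $G$. There are a subgroup $G_1$ of finite index and normal subgroups $K\le M$ of $G_1$, with $M/K$ central-by-finite, such that $\varphi$ is induced from a $G_1$-invariant trace on $M/K$.
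\end{theorem}
\begin{proof}
Let $(\pi,\xi)$ be the cyclic representation of $\varphi$. The state $\tau=\langle\,\cdot\,\xi,\xi\rangle$ is tracial and faithful on the von Neumann algebra $\pi(G)''$. This algebra is a factor because $\varphi$ is a character \cite{Tho64}.

Among the almost normal subgroups of positive mass, choose $N$ of maximal height. Let $G_2$ be a finite index normal subgroup of $G$ normalizing $N$. Replacing $N$ by $N\cap G_2$, we can assume $N\le G_2$. Then $p_N$ is a non-zero projection in the centre $\mathcal Z$ of $\pi(G_2)''$.

The finite group $G/G_2$ acts on $\mathcal Z$ by conjugation, and only scalars are fixed. If $q\in\mathcal Z$ is a non-zero projection, the sum of its translates under $G/G_2$ is thus a scalar, necessarily at least $1$. So $\tau(q)\ge1/[G:G_2]$. It follows that $\mathcal Z$ is finite-dimensional and that $G$ permutes its minimal projections transitively.

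Choose a minimal projection $q\le p_N$ in $\mathcal Z$, and let $G_1\ge G_2$ be its stabilizer. The projections $q_t=\pi(t)q\pi(t)^{-1}$, for $t\in G/G_1$, are orthogonal with sum $1$. So $\tau(q)=1/[G:G_1]$. Put
$$\psi(g)=\tau(q\pi(g))/\tau(q)\qquad(g\in G).$$
For $g\notin G_1$ we have
$$\tau(q\pi(g))=\tau(q\pi(g)q)=\tau(qq_g\pi(g))=0.$$
On $G_1$, the function $\psi$ is a trace, namely the coefficient of the unit vector $q\xi/\|q\xi\|$. Moreover
\begin{equation}\label{e:ind}
\varphi(g)=\sum_{t\in G/G_1}\tau(q_t\pi(g))=\frac1{[G:G_1]}\sum_{t\in G/G_1}\psi(t^{-1}gt).
\end{equation}

Let $K$ be the kernel of $\psi|_{G_1}$. It contains $N$, since $q\le p_N$. We claim that $\psi$ is reduced as a trace on $G_1/K$. Otherwise there is an infinite almost normal subgroup $L/K$ with $p_Lq\xi\ne0$. The projection $q$ commutes with $\pi(L)$, hence with $p_L$, so $p_L\xi\neq0$. Then $L$ is almost normal in $G$, has positive mass, and satisfies $h(L)>h(K)\ge h(N)$. This contradicts the choice of $N$.

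By Proposition \ref{p:van} and Lemma \ref{l:Y}, applied to $G_1/K$, the trace $\psi$ vanishes outside a central-by-finite normal subgroup $M/K$. Formula \eqref{e:ind} now says that $\varphi$ is induced from $M/K$.
\end{proof}

\subsection{Example: finite rank does not suffice}\label{s:ex1}

Choose primes $p_i,q_i$ for $i\ge1$, all distinct, and elements $\lambda_i\in\F_{p_i}^\times$ of order $q_i$. Consider the following operators on complex functions on $\F_{p_i}$: the translations, the multiplications by additive characters, and the dilation $c_i$ by $\lambda_i$. They generate an irreducible, non-abelian group $F_i$ of order $p_i^3q_i$ and derived length at most $3$, which is normally generated by $c_i$. Its normalized character $\chi_i$ has trivial kernel, and $\chi_i(c_i)=1/p_i$.

The $F_i$ have coprime orders, so the solvable group $G=\bigoplus_iF_i$ has Pr\"ufer rank at most $4$. The trace $\varphi=\prod_i\chi_i$ is a character, because its restriction to each $F_1\times\dots\times F_n$ is one.

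Suppose that $\varphi$ is induced from a virtually abelian $M/N$, where $M$ and $N$ are normal in a finite index subgroup $G_1$. For large $i$, all prime divisors of $|F_i|$ are large, so $F_i\le G_1$. Since $\varphi(c_i)\ne0$, the group $M$ contains a conjugate of $c_i$, hence contains $F_i$. For large $i$ again, the image of $F_i$ lies in a fixed abelian subgroup of finite index of $M/N$. So $[F_i,F_i]\le N$, and $\varphi=1$ on $[F_i,F_i]$. This is a contradiction.

\section{Invariant measures on $\Sub(G)$ and stability}\label{s:irs}

\subsection{Ergodic measures}

We repeatedly use the fact that an atom of an invariant probability measure has a finite orbit.

\begin{lemma}\label{l:sand}
Let $\mu$ be an IRS of $G$ for which no infinite almost normal subgroup is charged. Then there is an almost normal torsion subgroup $M$ with
$$\mu\{H\mid[M,M]\le H\le M\}>0.$$
\end{lemma}
\begin{proof}
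The function $\varphi(g)=\mu\{H\mid g\in H\}$ is a trace. It is the coefficient of the vector $(\delta_H)_H$ in $\int^\oplus\ell^2(G/H)\,d\mu(H)$, so
$$m_\varphi(L)=\int\frac{d\mu(H)}{[L:L\cap H]}\qquad(L\le G).$$
Suppose that $L$ is almost normal and has positive mass. By Lemma \ref{l:dense}, $L$ has countably many finite index subgroups, and all of them are almost normal in $G$. By the formula, one of them is charged. So $L$ is finite, and $\varphi$ is reduced. By Proposition \ref{p:van}, almost every $H$ is contained in $Y$.

Let $A=Z(Y)$, and let $T$ be its torsion subgroup. By Proposition \ref{p:main}, applied to the law of $H\cap A$, no infinite cyclic subgroup of $A$ is charged. So $H\cap A\le T$ almost surely, and then $HT/T$ embeds in the finite group $Y/A$.

There are countably many finite subgroups in $G/T$. Hence some subgroup $M$ satisfies $HT=M$ with positive probability. It is torsion and almost normal. As $T$ is central in $Y$, the equality $HT=M$ implies $[M,M]=[H,H]\le H$.
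\end{proof}

An Artinian abelian group $B$ is the union of its finite characteristic subgroups $B[n]$. So $\Aut(B)$ is a metrizable profinite group for the topology of pointwise convergence, and it acts continuously on $\Sub(B)$.

\begin{theorem}\label{t:irs}
An IRS $\mu$ of $G$ is ergodic if and only if it is homogeneous. In that case it has finite support, unless the corresponding group $M/N$ contains some $\Cp^2$.
\end{theorem}
\begin{proof}
Let $G_1,N,M,\K$ be as in the definition of a homogeneous IRS. By continuity, a $G_1$-invariant measure on $\Sub(M/N)$ is $\K$-invariant. So each $\K$-orbit carries exactly one $G_1$-invariant probability measure, which is therefore ergodic. Its average over $G/G_1$ is then $G$-ergodic.

Conversely, let $\mu$ be ergodic. We will use twice the following remark: a set of positive measure that is invariant under a subgroup of index $n$ has measure at least $1/n$.

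Choose a charged almost normal subgroup $N_0$ of maximal height, and a finite index normal subgroup $G_2$ normalizing it. By the remark, $\Sub(G)$ splits modulo null sets into finitely many $G_2$-ergodic pieces, which $G$ permutes transitively. One of them, $\Omega$, consists of subgroups containing $N_0$. Let $G_3$ be its stabilizer. After removing a null set, $\Omega$ is $G_3$-invariant and disjoint from its translates by elements outside $G_3$. A subgroup is fixed under conjugation by its own elements, so every $H\in\Omega$ lies in $G_3$.

Thus $\mu$ conditioned on $\Omega$ is an IRS of $G_3$. Let $K$ be the set of elements that belong to almost every $H\in\Omega$. It is a normal subgroup of $G_3$ containing $N_0$. By the maximality of $h(N_0)$, the law of $H/K$ satisfies the hypothesis of Lemma \ref{l:sand} in $G_3/K$. Let $M/K$ be the subgroup given by the lemma. Put $N=[M,M]K$, and let $G_1$ be the normalizer of $M$ in $G_3$. Then $G_1$ has finite index in $G$, the group $M/N$ is abelian and Artinian, and the $G_1$-invariant set
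$$\{H\mid N\le H\le M\}\simeq\Sub(M/N)$$
has positive measure.

The orbit space $\Sub(M/N)/\K$ is compact and metrizable. By the remark, the image of $\mu$ in it has no sets of arbitrarily small positive measure, so it has an atom. Hence some $\K$-orbit has positive $\mu$-measure. On that orbit, $\mu$ is proportional to the $\K$-invariant probability measure. The associated homogeneous IRS is absolutely continuous with respect to $\mu$, so it equals $\mu$ by ergodicity.

Finally, if $M/N$ contains no $\Cp^2$, then $\Sub(M/N)$ is countable \cite[Theorem C]{CGP10}. So $\mu$ is atomic and ergodic, and its support is finite.
\end{proof}

\begin{corollary}\label{c:free}
If an IRS $\mu$ of $G$ is ergodic under every finite index subgroup, then it is the Dirac measure at a normal subgroup. In particular, Corollary \ref{D} holds.
\end{corollary}
\begin{proof}
Let $\K S$ be the orbit defining $\mu$. If $\K_0$ is an open subgroup of $\K$, then $\K_0S$ has positive measure and is invariant under a finite index subgroup of $G$. So it has full measure. Letting $\K_0$ shrink to the identity, we find that $\mu$ is a Dirac measure.

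For Corollary \ref{D}, apply this to the law of the stabilizer of a point. Almost all stabilizers equal one normal subgroup, which is trivial by faithfulness.
\end{proof}

\subsection{Separable subgroups}

For $H\le G$, let $\overline H$ be the intersection of the finite index subgroups of $G$ containing $H$. The subgroup $H$ is \emph{separable} if $\overline H=H$. An IRS is \emph{co-sofic} if it is a weak-$*$ limit of IRS carried by finite index subgroups. The co-sofic IRS form a closed convex set.

\begin{lemma}\label{l:sep}
The separable subgroups form a countable closed subset of $\Sub(G)$.
\end{lemma}
\begin{proof}
Let $H\le G$, and let $L$ be a finitely generated dense subgroup of $H$. A finite index subgroup of $G$ containing $L$ contains $H$, so $\overline L=\overline H$. This proves countability.

If separable subgroups $H_n$ converge to $H$, then $L\le H_n$ for large $n$. So $\overline H=\overline L\le H_n$ for large $n$, and in the limit $\overline H\le H$.
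\end{proof}

\begin{proposition}\label{p:cosofic}
An IRS of $G$ is co-sofic if and only if it is carried by the separable subgroups.
\end{proposition}
\begin{proof}
Finite index subgroups are separable, so the condition is necessary by Lemma \ref{l:sep}.

Conversely, an IRS carried by the separable subgroups is atomic, by the same lemma. So it is enough to approximate the uniform measure on the conjugacy class of a separable almost normal subgroup $H$. We argue as in \cite[Section 8]{BLT19}. Let $G_1$ be the normalizer of $H$. Then $H$ is the intersection of a decreasing sequence of finite index normal subgroups $H_n$ of $G_1$. The averages over $G/G_1$ of the conjugates of $\delta_{H_n}$ converge to the required measure.
\end{proof}

\subsection{Conclusion for stability}

We need two further results. A finitely generated amenable group is permutation stable if and only if all its IRS are co-sofic \cite[Theorem 1.3]{BLT19}. The condition max-n is inherited by subgroups of finite index \cite{Wil70}.

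\begin{theorem}\label{t:stab}
For a finitely generated minimax group $G$, conditions $(i)$, $(ii)$ and $(iii)$ of Theorem \ref{E} are equivalent. When they hold, every ergodic IRS of $G$ is the uniform measure on a finite conjugacy class of subgroups.
\end{theorem}
\begin{proof}
$(i)\Rightarrow(ii)$. If $N$ is normal, the IRS $\delta_N$ is co-sofic. So $N$ is separable by Proposition \ref{p:cosofic}, that is, $G/N$ is residually finite.

$(ii)\Rightarrow(iii)$. Let $N_1<N_2<\cdots$ be a strictly increasing chain of normal subgroups. After dropping finitely many terms, all have the same height. Then $\bigcup_iN_i/N_1$ is an infinite torsion subgroup of $G/N_1$. By Theorem \ref{t:rob}, $G/N_1$ is not residually finite.

$(iii)\Rightarrow(i)$. Every quotient of a finite index subgroup of $G$ satisfies max-n. An Artinian abelian normal subgroup of such a quotient is a union of finite normal subgroups, so it is finite.

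This has two consequences. First, the group $M/N$ in Theorem \ref{t:irs} is finite, so each ergodic IRS is uniform on the conjugacy class of an almost normal subgroup $H$. Second, if $G_1$ is the normalizer of $H$, the subgroup $D$ that Theorem \ref{t:rob} attaches to $G_1/H$ is finite and divisible, hence trivial. So $H$ is separable.

By Proposition \ref{p:cosofic}, every ergodic IRS is co-sofic. By the Krein--Milman theorem, so is every IRS.
\end{proof}

\subsection{Example: triangular groups}

Fix a prime $p$ and $n\ge3$. Let $U$ be the group of upper unitriangular $n\times n$ matrices over $\Z[1/p]$. Let $a\in\Z^n$ act on $U$ through conjugation by $\operatorname{diag}(p^{a_1},\dots,p^{a_n})$. Take a subgroup $\Lambda\le\Z^n$ on which none of the forms $a_i-a_{i+1}$ vanishes identically. Then $G_\Lambda=U\rtimes\Lambda$ is a finitely generated minimax group. It contains $\Z[1/p]^2$, so it has uncountably many subgroups \cite[Theorem D]{CGP10}.

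The group $U$ has a central series, normal in $G_\Lambda$, with one factor $\Z[1/p]$ for each pair $i<j$. On this factor, $a$ acts by $p^{a_i-a_j}$. If $a_i-a_j$ is not identically zero on $\Lambda$, the invariant subgroups of the factor are the ideals of $\Z[1/p]$, which satisfy the ascending chain condition. Otherwise all its subgroups are invariant, and the chain condition fails.

By Theorem \ref{E}, the group $G_\Lambda$ is therefore permutation stable if and only if no form $a_i-a_j$ with $i<j$ vanishes identically on $\Lambda$. In particular it is stable for $\Lambda=\Z^n$. For $n=4$ and $\Lambda=\{a_1=a_4=0\}$, we recover the instability of Abels' group proved in \cite{BLT19}.

\begin{thebibliography}{KKN17}

\bibitem[AGV14]{AGV14} M.~Ab\'ert, Y.~Glasner, B.~Vir\'ag. Kesten's theorem for invariant random subgroups. \emph{Duke Math. J.} 163 (2014), 465--488.

\bibitem[BLT19]{BLT19} O.~Becker, A.~Lubotzky, A.~Thom. Stability and invariant random subgroups. \emph{Duke Math. J.} 168 (2019), 2207--2234.

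\bibitem[Bek07]{Bek07} B.~Bekka. Operator-algebraic superrigidity for $\mathrm{SL}_n(\Z)$, $n\ge3$. \emph{Invent. Math.} 169 (2007), 401--425.

\bibitem[BL89]{BL89} G.~Bergman, H.~Lenstra. Subgroups close to normal subgroups. \emph{J. Algebra} 127 (1989), 80--97.

\bibitem[BGK15]{BGK15} L.~Bowen, R.~Grigorchuk, R.~Kravchenko. Invariant random subgroups of lamplighter groups. \emph{Israel J. Math.} 207 (2015), 763--782.

\bibitem[CM84]{CM84} A.~Carey, W.~Moran. Characters of nilpotent groups. \emph{Math. Proc. Cambridge Philos. Soc.} 96 (1984), 123--137.

\bibitem[CGP10]{CGP10} Y.~de Cornulier, L.~Guyot, W.~Pitsch. The space of subgroups of an abelian group. \emph{J. London Math. Soc.} 81 (2010), 727--746.

\bibitem[Fur76]{Fur76} H.~Furstenberg. A note on Borel's density theorem. \emph{Proc. Amer. Math. Soc.} 55 (1976), 209--212.

\bibitem[HS18]{HS18} D.~Hadwin, T.~Shulman. Stability of group relations under small Hilbert--Schmidt perturbations. \emph{J. Funct. Anal.} 275 (2018), 761--792.

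\bibitem[Hal54]{Hal54} P.~Hall. Finiteness conditions for soluble groups. \emph{Proc. London Math. Soc.} 4 (1954), 419--436.

\bibitem[How77]{How77} R.~Howe. On representations of discrete, finitely generated, torsion-free, nilpotent groups. \emph{Pacific J. Math.} 73 (1977), 281--305.

\bibitem[Ish26]{Ish26} H.~Ishikura. Free metabelian groups are permutation stable. \emph{Groups Geom. Dyn.} 20 (2026), 449--474.

\bibitem[KKN17]{KKN17} A.~Kar, P.~Kropholler, N.~Nikolov. On growth of homology torsion in amenable groups. \emph{Math. Proc. Cambridge Philos. Soc.} 162 (2017), 337--351.

\bibitem[LR04]{LR04} J.~Lennox, D.~Robinson. \emph{The theory of infinite soluble groups}. Oxford University Press, 2004.

\bibitem[LL22]{LL22} A.~Levit, A.~Lubotzky. Infinitely presented permutation stable groups and invariant random subgroups of metabelian groups. \emph{Ergodic Theory Dynam. Systems} 42 (2022), 2028--2063.

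\bibitem[LV22]{LV22} A.~Levit, I.~Vigdorovich. Characters of solvable groups, Hilbert--Schmidt stability and dense periodic measures. arXiv:2206.02268.

\bibitem[Rob72]{Rob72} D.~Robinson. \emph{Finiteness conditions and generalized soluble groups, Part 2}. Springer, 1972.

\bibitem[Tho64]{Tho64} E.~Thoma. \"Uber unit\"are Darstellungen abz\"ahlbarer, diskreter Gruppen. \emph{Math. Ann.} 153 (1964), 111--138.

\bibitem[Wil70]{Wil70} J.~S.~Wilson. Some properties of groups inherited by normal subgroups of finite index. \emph{Math. Z.} 114 (1970), 19--21.

\end{thebibliography}

\end{document}
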